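\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Def}[thm]{Definition}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\gln}{\mathfrak{gl}_n}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sk}{\mathsf{s}}
\newcommand{\dr}{{\rm dr}}
\newcommand{\so}{{\rm I}}
\newcommand{\st}{{\rm II}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\la}{\lambda}

\begin{document}

\begin{center}
{\LARGE\bf Completeness of Conserved Charges and\\[2mm] Euler-Scale Correlation Functions\\[3mm] in $\gln$-Invariant Spin Chains}
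\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
We classify the conserved quantities of the infinite $\gln$-invariant spin chain, $n\ge2$, at infinite temperature. Every conserved quantity with a square-summable density lies in the closed span of the symmetry generators and of the charges attached to rectangular auxiliary representations.

As a consequence, we compute the Euler-scale limit of the time-dependent two-point function of arbitrary local operators. It coincides with the prediction of generalized hydrodynamics. In particular, all Drude weights are obtained exactly, and those of the $\mathfrak{sl}_n$ currents vanish. The string hypothesis is not used.
\end{abstract}

\section{Introduction}

The algebraic Bethe ansatz for models with higher-rank symmetry has reached a mature form. Liashyk, Pakuliak and Ragoucy describe the Bethe vectors uniformly for all classical series in \cite{LPR,LPR2}, and they name correlation functions as the application in view. These remain hard to reach. For static correlations of the $\gln$ chain, see \cite{RK,BHN,JB}. Time-dependent correlations in a thermal state require in principle a double sum over all Bethe vectors.

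Generalized hydrodynamics \cite{CDY,BCDF} predicts the outcome of this sum when distance and time are large and comparable, a regime called the \textsl{Euler scale} \cite{DS,ID}. The prediction rests on the assumption that all conserved quantities are known. This is a delicate point. For the Heisenberg chain the local charges are not sufficient: Ilievski, Medenjak and Prosen found further quasi-local charges, built on auxiliary spaces of higher spin \cite{IMP}. Under the string hypothesis these charges determine the densities of Bethe roots \cite{IQDB}, and this is the usual reason to believe that the list is now complete. The nested case was studied in \cite{FP}.

On the rigorous side, Doyon proved that Euler-scale correlations are given by a projection on the Hilbert space of \textsl{all} extensive conserved quantities \cite{Doy}. That theorem does not identify the space, so the known charges give only lower bounds of Mazur type \cite{IP}. Mean values of currents in Bethe states are known in finite volume \cite{BPP}, and a Bethe ansatz argument for the vanishing of the spin Drude weight at $n=2$ is given in \cite{CPC}. Such computations take the limit of large time before the limit of large volume, and they cannot exclude quantities which are conserved only on the infinite chain. To our knowledge, completeness has been open even for $n=2$.

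In this paper we prove it for every $n\ge2$ at infinite temperature, and we derive the Euler-scale correlation functions from it.

The idea is the following. When an auxiliary particle crosses the chain, it displaces every conserved density. The mean displacement is a positive operator, an analogue of the Wigner--Smith time delay \cite{Smi}. For the fundamental particle at zero rapidity it is the identity. The fusion relations give linear equations between these operators, with source terms of rank one, and solving the equations yields a resolution of the identity. The outcome resembles the completeness of squared eigenfunctions in inverse scattering \cite{Kau}. The proof also uses the lattice boost \cite{Tet}, in the manner of a virial theorem, and the kernel identity for inner functions \cite{NF}.

The plan is as follows. Section~\ref{s2} states the results. Section~\ref{s3} sets up the model and lists the facts about $R$-matrices that we quote. The delay operators are constructed in section~\ref{s4}, and their fusion relations are proved in section~\ref{s5}. Section~\ref{s6} completes the proofs. Appendix~\ref{A} contains an estimate for large auxiliary representations, and appendix~\ref{B} solves the linear equations.

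\section{Main results}\label{s2}

Let $V=\mathbb{C}^n$ and $\fg=\mathfrak{sl}_n$. We place a copy of $V$ at each site of $\mathbb{Z}$ and consider the Hamiltonian
\[
H=\sum_x P_{x,x+1},
\]
where $P$ is the permutation. For a local operator $A$ we write $A_x$ for its translate by $x$, and $A(t)=e^{iHt}Ae^{-iHt}$. The symbol $\tau$ denotes the normalized trace over all spaces present. On the chain it is the infinite-temperature state.

\begin{Def}
The space $\cH$ of extensive observables is the Hilbert space obtained from the local operators and the semidefinite form
\[
\langle A,B\rangle=\sum_x\big(\tau(A_x^*B)-\tau(A^*)\tau(B)\big).
\]
The space $\cQ\subset\cH$ of conserved charges consists of the vectors fixed by the time evolution. The orthogonal projection on $\cQ$ is denoted by $\PP$.
\end{Def}

The traceless one-site operators form a copy of $\fg$ in $\cQ$. We write $A^\fg$ for the orthogonal projection of $A$ on it.

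Let $M_{a,s}$ be the irreducible $\gln$-module whose Young diagram is a rectangle with $a$ rows and $s$ columns, and let $E_{ij}$ be the generators acting in it. With $e_{ij}$ the matrix units of $V$, set
\begin{equation}\label{L}
L(u)=\Omega+\frac{a-s}2-u,\qquad \Omega=\sum_{i,j}E_{ij}\otimes e_{ji}.
\end{equation}
The monodromy matrix of an interval is $T_{[p,q]}=L_q\cdots L_p$. For real $\la$, the charge $X_{a,s}(\la)$ is defined by
\begin{equation}\label{X}
\langle X_{a,s}(\la),A\rangle=-\tau\big(T^{-1}(\partial_uT)\,A\big)\big|_{u=i\la}.
\end{equation}
Here $A$ is any traceless local operator and $T$ is taken on an interval containing its support. We show in section~\ref{s43} that $X_{a,s}(\la)\in\cQ$. For $n=2$ these are the charges of \cite{IMP}. Unless stated otherwise, the indices run over $1\le a\le n-1$ and $s\ge1$.

\begin{thm}\label{T1}
The space $\cQ$ is the closed linear span of $\fg$ and of the charges $X_{a,s}(\la)$.
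\end{thm}

To describe the projection $\PP$ we need three functions. In the language of the thermodynamic Bethe ansatz they are the filling, the total density and the velocity of the strings:
\begin{equation}\label{data}
\begin{gathered}
\vt_{a,s}=\frac{a(n-a)}{(s+a)(s+n-a)},\qquad
v_{a,s}(\la)=-\frac{d}{d\la}\log\rho_{a,s}(\la),\\
\rho_{a,s}(\la)=\frac{(s+a)(s+n-a)}{2\pi n\,\big(\la^2+\frac14(s+a-1)^2\big)\big(\la^2+\frac14(s+a+1)^2\big)} .
\end{gathered}
\end{equation}
Put $w_{a,s}=\vt_{a,s}(1-\vt_{a,s})\rho_{a,s}$. For a local operator $A$, the function $\chi_{a,s}(\la)=\langle X_{a,s}(\la),A\rangle$ is rational. We set $\chi_{0,s}=\chi_{n,s}=\chi_{a,0}=0$ and define the \textsl{dressed value} of $A$ by
\begin{equation}\label{dr}
\begin{split}
-2\pi w_{a,s}\,A^\dr_{a,s}={}&\chi_{a,s}(\la+\tfrac i2)+\chi_{a,s}(\la-\tfrac i2)\\
&-\vt_{a,s}(\chi_{a+1,s}+\chi_{a-1,s})-(1-\vt_{a,s})(\chi_{a,s+1}+\chi_{a,s-1}).
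\end{split}
\end{equation}
Thus $A^\dr_{a,s}(\la)$ is a rational function, computed by finite-dimensional traces.

\begin{thm}\label{T2}
The map $\PP A\mapsto(A^\fg,A^\dr)$ extends to a unitary operator
\[
\cQ\;\longrightarrow\;\fg\oplus\bigoplus_{a,s}L^2(\mathbb{R},w_{a,s}\,d\la).
\]
\end{thm}

\begin{thm}\label{T3}
For all local operators $A,B$ and all real $k$,
\begin{multline}\label{euler}
\lim_{t_0\to\infty}\frac1{t_0}\int_0^{t_0}dt\sum_xe^{ikx/t}\Big(\tau\big(A_x(t)^*B\big)-\tau(A^*)\tau(B)\Big)\\
=\langle A^\fg,B^\fg\rangle+\sum_{a,s}\int_{\mathbb{R}}e^{ikv_{a,s}(\la)}\,\overline{A^\dr_{a,s}(\la)}\,B^\dr_{a,s}(\la)\,w_{a,s}(\la)\,d\la .
\end{multline}
If $A$ or $B$ belongs to $\cQ$, the limit $t\to\infty$ exists without the time average.
\end{thm}

\begin{cor}\label{C}
Let $q$ and $j$ be local operators with $i[H,q_x]=j_x-j_{x+1}$. The Drude weight of the current $j$ is
\[
\lim_{t_0\to\infty}\frac1{t_0}\int_0^{t_0}\langle j(t),j\rangle\,dt=\sum_{a,s}\int_{\mathbb{R}}v_{a,s}^2\,|q^\dr_{a,s}|^2\,w_{a,s}\,d\la .
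\]
It vanishes when $q\in\fg$.
\end{cor}

\section{The $\gln$-invariant chain}\label{s3}

\subsection{Local operators and momentum}

Let $L^2$ be the completion of the local operators for $(A,B)=\tau(A^*B)$. Normalized partial traces are indicated by a subscript on $\tau$. Let $S$ be the translation by $-1$, and let $\cK\subset L^2$ be the closure of the operators supported on the sites $x\le0$. We identify $\cH$ with
\[
\cK\ominus S\cK=\{q\in\cK:\ \tau_0(q)=0\},
\]
the space of operators whose rightmost nontrivial site is $0$. Every $B\in L^2$ has an expansion and a Fourier transform,
\[
B=\tau(B)+\sum_x(B^{(x)})_x,\qquad \hat B(k)=\sum_xe^{ikx}B^{(x)},\qquad B^{(x)}\in\cH .
\]
When the series converges absolutely, we call $\hat B(0)$ the \textsl{class} of $B$. For a local operator this is its image in $\cH$.

The Fourier transform turns $[H,\cdot\,]$ into
\[
\delta(k)=e^{ik}\delta_++\delta_0+e^{-ik}\delta_-,\qquad \delta_+q=S[P_{0,1},q],\qquad\delta_-=\delta_+^* .
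\]
The operators $\delta_\pm$ are bounded. Local vectors obey $\|\delta(k)^jq\|\le C^jj!\,\|q\|$, so $\delta(k)$ is essentially self-adjoint on them. We write $\delta=\delta(0)$ and $\delta'=i(\delta_+-\delta_-)$. Then $\cQ=\ker\delta$.

\subsection{$R$-matrices}\label{s32}

The operator \eqref{L} satisfies
\begin{equation}\label{unit}
L(u)L(-u)=\tfrac14(a+s)^2-u^2,\qquad L(u)^*=L(\bar u).
\end{equation}
It defines the evaluation module $M_{a,s}(u)$ over the Yangian. To a tensor product $N=M^1(u_1)\otimes\dots\otimes M^m(u_m)$ of such modules we attach $L_N=L^1(u_1)\cdots L^m(u_m)$. We call $N$ \textsl{admissible} if $|\Rea u_j|<1/2$ for all $j$. We call it \textsl{unitary} if, in addition, it carries a scalar product for which $L_N$ is a multiple of a unitary operator, and stays so under a common imaginary shift of the $u_j$. This is the case when all $u_j$ are imaginary.

We use the following known facts.

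\medskip\noindent{\bf (R1)} \cite{Mol,KNS} There is an $R$-matrix $R=R_{N,N'}$, rational in the differences of the parameters and defined up to a scalar, such that
\begin{equation}\label{RLL}
R\,L_NL_{N'}=L_{N'}L_N\,R .
\end{equation}
It commutes with $\fg$, preserves the submodules of either factor, and is the ordered product of the $R$-matrices of pairs of evaluation modules. It tends to $1$ at infinite separation of the parameters. Moreover $R_{N',N}\propto R_{N,N'}^{-1}$ and $R_{N,V(0)}\propto L_N$.

\medskip\noindent{\bf (R2)} \cite{NT,Mol} Tensor products with generic parameters are irreducible. The $R$-matrix of $M_{a,s}(u)$ and $M_{b,r}(u')$, normalized on the highest vector, is regular and invertible for
\[
|\Rea(u-u')|<1+\tfrac12\big(|a-b|+|s-r|\big).
\]

\noindent{\bf (R3)} \cite{KRS,Mac} Let $M=M_{a,s}$ and $R(x)=R_{M(x),M(0)}$. The $\fg$-module $M\otimes M$ is multiplicity-free. Its components are labeled by the Young diagrams $\nu$ with at most $\min(a,n-a)$ rows and $s$ columns. The operator $\check R(x)=PR(x)$ acts on them by
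\begin{equation}\label{spec}
\prod_{(i,j)\in\nu}\frac{s+i-j+x}{s+i-j-x}.
\end{equation}
The product $R(x)^{t_1}R(n-x)^{t_1}$ of partial transposes is a scalar.

\medskip\noindent{\bf (R4)} \cite{KNS,Her} The $T$-system holds as an exact sequence
\begin{equation}\label{Tsys}
\begin{gathered}
0\to N_\so\to M_{a,s}(u-\tfrac12)\otimes M_{a,s}(u+\tfrac12)\to N_\st\to0,\\
N_\so=M_{a+1,s}(u)\otimes M_{a-1,s}(u),\qquad N_\st=M_{a,s+1}(u)\otimes M_{a,s-1}(u).
\end{gathered}
\end{equation}
Both $N_\so=\ker\check R(-1)$ and $N_\st$ are irreducible.

\medskip
The modules $M_{0,s}$, $M_{n,s}$ and $M_{a,0}$ are one-dimensional. A comparison of quantum determinants shows that, with the normalization \eqref{L}, no scalar factors arise in \eqref{Tsys}. By Weyl's formula, $\dim N_\so=\vt_{a,s}(\dim M_{a,s})^2$.

\subsection{A degenerating family of unitary modules}\label{s33}

Let $\la$ and $u$ be real, with $|u|<1/2$. By \eqref{unit} and \eqref{RLL}, the module $N=M(i\la-u)\otimes M(i\la+u)$ satisfies $L_N^*\check R(-2u)L_N\propto\check R(-2u)$. The operator $\check R(-2u)$ is positive by \eqref{spec}, so $N$ is unitary.

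Put $1-2u=\ve^2$ and denote this module by $N_\ve(\la)$. We conjugate by $\check R(-2u)^{1/2}$, so that it acts in the fixed Hilbert space $N_\so\oplus N_\st$. The conjugating operator has a simple zero in $\ve$ on $N_\so$ and is invertible on $N_\st$. Before conjugation, the block of $L$ which maps $N_\so$ to $N_\st$ is divisible by $\ve^2$. This gives the following property.

\medskip\noindent{\bf (D)} \textsl{The operator $L_{N_\ve}$ is analytic at $\ve=0$. Its diagonal blocks are even in $\ve$ and its off-diagonal blocks are odd. At $\ve=0$ it equals $L_{N_\so}\oplus L_{N_\st}$. Likewise, an $R$-matrix with one factor $N_\ve$ is analytic, and block-diagonal in this factor at $\ve=0$, provided that its elementary factors are regular and invertible there.}

\medskip
By irreducibility, the scalar products induced on $N_\so$ and $N_\st$ are the standard ones.

\section{Delay operators}\label{s4}

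\subsection{Mixing}

Let $\End_0N$ be the space of traceless operators in $N$. For $Z\in\End_0N\otimes\cK$, we conjugate by the $L$-operator at site $1$, translate back, and separate the trace part:
\begin{equation}\label{Phi}
S\big(L_1ZL_1^{-1}\big)=\Phi Z+1\otimes\beta Z,\qquad \Phi Z\in\End_0N\otimes\cK .
\end{equation}
Cyclicity of the trace gives $\beta Z\in\cH$. If $N$ is unitary, then $\Phi^*\Phi+\beta^*\beta=1$.

Let $\sigma_\mu$ be an orthonormal Hermitian basis of $\End V$. Then $\Phi=\sum_\mu\varphi_\mu\otimes s_\mu$, where $\varphi_\mu$ acts in $\End_0N\simeq\End N/\mathbb{C}$ and $s_\mu$ appends $\sigma_\mu$ on the right. The $s_\mu$ are isometries of $\cK$ with orthogonal ranges. Hence $\Phi^{*j}\Phi^j=\mathcal{F}^j(1)\otimes1$, where $\mathcal{F}(Y)=\sum_\mu\varphi_\mu^*Y\varphi_\mu$ is a positive map in finite dimension. Let $r(N)$ be the spectral radius of $\mathcal{F}$.

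We shall use the linear map of $\End(N\otimes N')$ given by $\cL(A\otimes C)=A\,R^{-1}C\,R$, where $R=R_{N,N'}$. By \eqref{RLL} it satisfies
\begin{equation}\label{int}
\cL\big(L_NAL_N^{-1}\cdot L_{N'}CL_{N'}^{-1}\big)=L_{N\otimes N'}\,\cL(A\otimes C)\,L_{N\otimes N'}^{-1}.
\end{equation}
Finally, put $\cE_N(A)=\tau_V(L_NAL_N^{-1})$. For unitary $N$ this is a contraction, and its fixed points are the operators commuting with $L_N$.

\begin{prop}\label{mix}
For every admissible $N$ one has $r(N)<1$. For $N=N_\ve(\la)$, with $\la$ in a compact set, there are $C,c>0$ such that
\begin{equation}\label{gap}
\|\Phi^j\|\le Ce^{-c\ve^2j}.
\end{equation}
\end{prop}

\begin{proof}
Let $N^\sharp$ be obtained from $N$ by $u_j\mapsto-\bar u_j$, so that $L_{N^\sharp}\propto(L_N^*)^{-1}$. Consider the map
\[
A\otimes C\mapsto\tau_V\big(L_{N^\sharp}AL_{N^\sharp}^{-1}\cdot L_NCL_N^{-1}\big).
\]
It fixes $1\otimes1$. On $(\End N^\sharp/\mathbb{C})\otimes(\End N/\mathbb{C})$ it induces $\sum_\mu\bar\varphi_\mu\otimes\varphi_\mu$, which has the eigenvalue $r(N)$ by the Perron--Frobenius theorem.

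By \eqref{int}, this map has the same characteristic polynomial as $\cE_{N^\sharp\otimes N}$. Indeed, $\cL$ is invertible for a generic relative shift of the two modules, and the general case follows by continuity. In the same way, \eqref{RLL} allows us to reorder the factors. We reorder $N^\sharp\otimes N$ into $W=\bigotimes_j\big(M^j(-\bar u_j)\otimes M^j(u_j)\big)$, which is unitary by section~\ref{s33}. It follows that $r(N)\le1$, and that $r(N)<1$ whenever the entries of $L_W$ generate $\End W$.

The last condition holds for at least one choice of parameters. Take the $u_j$ generic, so that $W$ is irreducible, and shift them all by $i\la$. Up to a scalar, $L_W=1+\la^{-1}\ell$ with $\ell=I+\la^{-1}J+O(\la^{-2})$. The off-diagonal entries of $I$ and $J$ generate the action of $Y(\fg)$. For $i\ne j$ one has
\[
[\ell_{ii},\ell_{ij}]={\rm const}\cdot\big(I_{ij}+2\la^{-1}J_{ij}\big)+O(\la^{-2}),
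\]
with a nonzero constant. So the algebra generated by the entries of $L_W$ contains elements tending to $I_{ij}$ and to $J_{ij}$. For large $\la$ it is therefore $\End W$.

The function $\log r(N)=2\inf_j2^{-j}\log\|\Phi^{2^j}\|$ is plurisubharmonic in the $u_j$. It is nonpositive, and negative at one point. By the maximum principle it is negative everywhere.

Now consider it as a subharmonic function of $u$, for $N=M(i\la-u)\otimes M(i\la+u)$. It is nonpositive for $|u|<1/2$, and bounded by a negative constant for $|u|\le1/4$. Comparison with a harmonic function on the annulus gives $r(N_\ve)\le e^{-c\ve^2}$. The powers of $\mathcal{F}$ are uniformly bounded, by unitarity. Take $m=\lceil K\ve^{-2}\rceil$ with $K$ large, and let $D$ be the dimension of the space in which $\mathcal{F}$ acts. The Cayley--Hamilton theorem for $\mathcal{F}^m$ gives $\|\mathcal{F}^{mD}\|\le Ce^{-cK}\le1/2$. This proves \eqref{gap}.
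\end{proof}

Since $r$ is upper semicontinuous, the exponential decay of $\Phi^j$ is locally uniform in the parameters. The proposition also holds with $L_N^{-1}$ in place of $L_N$, because $L_N^{-1}$ is proportional to the $L$-operator of an admissible module.

\subsection{The action of an auxiliary particle}\label{s42}

Let $N$ be unitary. For a local $Z\in\End N\otimes L^2$, the limits
\[
\theta^+Z=\lim_{j\to\infty}T_{[1,j]}\,Z\,T_{[1,j]}^{-1},\qquad \theta^-Z=\lim_{j\to\infty}T_{[-j,0]}^{-1}\,Z\,T_{[-j,0]}
\]
exist and act trivially in $N$. Indeed, the traceless part decays exponentially by proposition~\ref{mix}, and the trace part commutes with the remaining $L$-operators. The maps $\theta^\pm:\End N\otimes L^2\to L^2$ are isometric. They are onto, since a local $B$ equals $\theta^+(T_{[1,j]}^{-1}BT_{[1,j]})$ for large $j$, and similarly for $\theta^-$. The unitary operator $\Gamma_N=\theta^-(\theta^+)^{-1}$ acts by
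\[
\Gamma_NB=\lim_{j\to\infty}T_{[-j,j]}^{-1}\,B\,T_{[-j,j]} .
\]
It commutes with translations, and \eqref{RLL} gives $\Gamma_{N\otimes N'}=\Gamma_N\Gamma_{N'}=\Gamma_{N'}\Gamma_N$. The operators $\Gamma_N^{\pm1}B$ have exponential tails. Hence the Fourier transform of $\Gamma_N$ is a strongly continuous family of unitary operators $\gamma_N(k)$ in $\cH$. We write $\gamma_N=\gamma_N(0)$.

Iterating \eqref{Phi}, we find $\widehat{\theta^+Z}(k)=\Xi_N(k)Z$ for $Z\in\End_0N\otimes\cK$, where
\[
\Xi_N(k)=e^{ik}\beta\,(1-e^{ik}\Phi)^{-1}.
\]

\begin{Def}
Put $\Xi_N=\Xi_N(0)$. The delay operator of $N$ is the bounded positive operator $\Delta_N=\Xi_N\Xi_N^*$ in $\cH$. For $N=M_{a,s}(i\la)$ we denote it by $\Delta_{a,s}(\la)$.
\end{Def}

\begin{prop}\label{delay}
One has $\Delta_N=i\gamma_N^*\,\partial_k\gamma_N(k)|_{k=0}$. Consequently
\begin{gather}
\Delta_{N\otimes N'}=\Delta_N+\gamma_N^*\Delta_{N'}\gamma_N,\label{add}\\
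\Delta_{1,1}(\la)=1-\la\,\delta'+O(\la^2).\label{D11}
\end{gather}
Moreover, $\gamma_N$ commutes with $\PP$.
\end{prop}

\begin{proof}
The map $\theta^-$ sends $\End N\otimes\cK$ onto $\cK$, and $\theta^+$ is the identity on $\cK$. Therefore $\theta^+(\End_0N\otimes\cK)=\Gamma_N^{-1}\cK\ominus\cK$. Let $\Pi$ be the projection on this space, and $\Pi_0$ the projection on $\cK\ominus S\cK$. Then $\Pi-S\Pi S^{-1}=\Gamma_N^{-1}\Pi_0\Gamma_N-\Pi_0$. In terms of Fourier kernels this reads
\[
\big(1-e^{i(k'-k)}\big)\,\Xi_N(k)\,\Xi_N(k')^*=\gamma_N(k)^*\gamma_N(k')-1 .
\]
The first claim and \eqref{add} follow.

For $N=V(u)$ we have $L=(1-uP)P$, so that, for local $B$,
\begin{equation}\label{reg}
\Gamma_{V(i\la)}B=S\big(B+i\la[H,B]\big)+O(\la^2).
\end{equation}
Thus $\gamma_{V(i\la)}(k)=e^{-ik}(1+i\la\delta(k)+\dots)$ on local vectors. As $\Delta_{1,1}(\la)$ is analytic in norm, this gives \eqref{D11}. By Chernoff's product formula, $(\gamma_{V(it/m)})^m\to e^{it\delta}$ strongly. Hence every $\gamma_N$ commutes with $e^{it\delta}$, and so with $\PP$.
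\end{proof}

Two further properties will be needed. The first is analyticity. For local $q$, the vector $\gamma_Nq$ extends holomorphically to all admissible parameters, as the limit of the classes of $\tau_N(T^{-1}qT)$. The transpose $\Xi_N^{\rm t}$ with respect to the bilinear trace forms is also holomorphic, and it equals $\Xi_N^*$ for unitary $N$. So, for every $q\in\cH$,
\begin{equation}\label{hol}
\langle q,\Delta_Nq\rangle=\tau\big(\Xi_N^{\rm t}(q^*)\,\Xi_N^{\rm t}(q)\big)
\end{equation}
is the restriction of a holomorphic function of the admissible parameters.

The second property concerns two unitary modules $N,N'$ with a regular invertible $R$-matrix. Define the matrix $G:\End_0N'\to\End_0N$ by $(A,GC)=(\theta^+_NA,\theta^+_{N'}C)$. We apply \eqref{int} on a long interval and take the trace. This gives
\begin{equation}\label{G}
(A,GC)=\tau\big(A^*R^{-1}C\,R\big).
\end{equation}
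On the other hand $G\otimes1=\sum_j\Phi^{*j}\beta^*\beta'\Phi'^j$, so that $\beta^*\beta'=G-\Phi^*G\Phi'$. Therefore
\begin{equation}\label{TT}
\Xi_N^*\,\Xi_{N'}=(1-\Phi^*)^{-1}G+G\,(1-\Phi')^{-1}-G .
\end{equation}

\subsection{The charges}\label{s43}

Let $M=M_{a,s}$, $u=i\la$ and $\eta=\theta^-(L_0^{-1})$. Tracing $L^{-1}$ over either of its factors gives a scalar. Hence $X=\eta-\tau(\eta)$ lies in $\cH$. It is self-adjoint, and it is bounded and continuous in $\la$. Since $\partial_uL=-1$, it satisfies \eqref{X}. So $X=X_{a,s}(\la)$. In particular $X_{1,1}(0)$ is the class $h$ of $P_{-1,0}$.

\begin{lemma}\label{charges}
One has $X\in\cQ$ and $\Delta_{M(u)}h=\gamma_{M(u)}^*X$. Let $N$ be unitary, with $R=R_{M(u),N}$ regular and invertible. Then the component of $\Xi_N^*X$ in $\End_0N\otimes1$ is the traceless part of $-\tau_M(R^{-1}\partial_uR)$.
\end{lemma}

\begin{proof}
The commutation relations of $\gln$ give Sutherland's identity
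\[
[P_{x-1,x},L_xL_{x-1}]=L_x-L_{x-1}.
\]
It implies $\gamma_{M(u)}(k)h=h+(e^{-ik}-1)X$, which yields the formula for $\Delta_{M(u)}h$. With $Z_x=-L_x^{-1}$, $T=T_{[p,q]}$, and $H_{[p,q]}$ the Hamiltonian of the interval, it also implies
\[
[H_{[p,q]},T^{-1}\partial_uT]=T^{-1}(\partial_uZ_q)T-\partial_uZ_p+[Z_p,T^{-1}\partial_uT].
\]
Each term on the right has zero trace against a traceless operator supported away from $p$ and $q$. So $X$ is orthogonal to $\delta B$ for all local $B$, that is, $X\in\cQ$.

For the last claim, let $A\in\End_0N$ and $\mathcal{T}=R\,T_M$, on the interval $[1,j]$. As $j\to\infty$, the operator $T_NAT_N^{-1}$ becomes trivial in $N$ exponentially fast. By Schur's lemma, $\tau_N(R^{-1}\partial_uR)$ is a scalar. Therefore
\[
\langle X,\theta^+_NA\rangle=-\lim_j\tau\big(\mathcal{T}^{-1}(\partial_u\mathcal{T})\,T_NAT_N^{-1}\big).
\]
By \eqref{RLL} we have $T_N^{-1}\mathcal{T}T_N=T_MR$. The trace of $T_M^{-1}\partial_uT_M$ over the sites is again a scalar. So the right-hand side equals $-\tau(R^{-1}(\partial_uR)A)$.
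\end{proof}

\section{Fusion relations for the delay operators}\label{s5}

\subsection{The limit $\ve\to0$}

We fix $a,s$ and write $\vt=\vt_{a,s}$. Let $\varpi\in\End_0N_\ve$ be the operator equal to $1-\vt$ on $N_\so$ and to $-\vt$ on $N_\st$. Then $\tau(\varpi^2)=\vt(1-\vt)$.

\begin{prop}\label{deg}
As $\ve\to0$, the operator $\gamma_{N_\ve}$ tends weakly to $\vt\gamma_{N_\so}+(1-\vt)\gamma_{N_\st}$. For every $q\in\cH$ there is a function $c_{a,s}[q]\in L^2_{\rm loc}(\mathbb{R})$ such that
\begin{equation}\label{lim}
\Xi_{N_\ve(\la)}^*q\;\longrightarrow\;\big(\Xi_{N_\so}^*q\oplus\Xi_{N_\st}^*q\big)+c_{a,s}[q](\la)\,\varpi\otimes1\qquad\text{in }L^2_{\rm loc}(d\la).
\end{equation}
\end{prop}

\begin{proof}
We split $\End_0N_\ve$ into the \textsl{fast} part $\End_0N_\so\oplus\End_0N_\st$ and the \textsl{slow} part, which is spanned by $\varpi$ and the off-diagonal blocks. They are labeled by ${\rm f}$ and ${\rm s}$.

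\medskip\noindent{\it Step 1: local vectors.}
On $\End_0N_\ve\otimes1$, the operator $\Phi^*$ acts as $\cE^*(A)=\tau_V(L^{-1}AL)$. We claim that at $\ve=0$ its fixed space is $\mathbb{C}\varpi$. The fast part contains no fixed vector, by proposition~\ref{mix}. Suppose that $A,A':N_\so\to N_\st$ are fixed. Then $A^*A'$ and $A'A^*$ commute with $L$, so they are scalars. Hence such maps form a $\fg$-module of dimension at most one, and they are $\fg$-invariant. They vanish, because $M\otimes M$ is multiplicity-free. This proves the claim.

Let $q$ be local and traceless, and let $y$ be the trace of $T^{-1}qT$ over the sites of its support. By (D), $y$ is analytic in $\ve$ and is fast at $\ve=0$. Its component along $\varpi$ is $O(\ve^2)$, and its off-diagonal part is $O(\ve)$. In the same way, $\cE^*$ couples $\varpi$ to the off-diagonal blocks at order $\ve$ and to the fast part at order $\ve^2$. The Schur complement of $1-\cE^*$ on $\mathbb{C}\varpi$ is therefore analytic and $O(\ve^2)$. By \eqref{gap}, its modulus is at least $c\ve^2$. Consequently, locally uniformly in $\la$,
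\begin{equation}\label{res}
(1-\cE^*)^{-1}y\;\longrightarrow\;\big((1-\cE^*_{\rm ff})^{-1}y\big)\big|_{\ve=0}+{\rm const}\cdot\varpi .
\end{equation}

Each factor $\Phi^*$ removes one site. So $\Xi^*q=\sum_j\Phi^{*j}\beta^*q$ consists of finitely many terms, continuous at $\ve=0$, and of the tail $(1-\cE^*)^{-1}y\otimes1$. Thus \eqref{res} proves \eqref{lim} for local $q$.

Let $q'$ be a second local vector. Then $\langle q',\gamma_{N_\ve}q\rangle=\sum_x(q'_x,\Gamma_{N_\ve}q)$ consists of finitely many continuous terms and of a tail $\tau\big(y'(1-\cE^*)^{-1}y\big)$, where $y'$ is fast at $\ve=0$. The term with $\varpi$ drops out of the limit. This proves the first claim.

\medskip\noindent{\it Step 2: a uniform bound.}
To extend \eqref{lim} to all $q$, it is enough to prove that
\begin{equation}\label{carl}
\int_J\|\Xi_{N_\ve(\la)}^*q\|^2\,d\la\le C\|q\|^2
\end{equation}
for each interval $J$ of length $1/4$, uniformly for small $\ve$. The vector $z=\Xi^*q$ solves $z=\beta^*q+\Phi^*z$. By proposition~\ref{mix} for $N_\so$ and $N_\st$, the operator $(1-\Phi_{\rm ff})^{-1}$ is uniformly bounded. So $\|z_{\rm f}\|\le C(\|q\|+\|z_{\rm s}\|)$, and we only need to bound $z_{\rm s}$.

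Regard the matrices $G$ for the pairs $N_\ve(\la),N_\ve(\la')$ as the kernel of an integral operator on $J$. It is a Gram operator, and $0\le G\le1$. Compose the map $q\mapsto z_{\rm s}$ with its adjoint and use \eqref{TT}. We see that it suffices to bound
\begin{equation}\label{two}
G_{\rm ss}\,[(1-\Phi)^{-1}]_{\rm ss}+G_{\rm sf}\,[(1-\Phi)^{-1}]_{\rm fs}.
\end{equation}
By \eqref{gap}, $(1-\Phi)^{-1}=O(\ve^{-2})$. By (D), the block $\Phi_{\rm fs}$, which maps the slow part to the fast part, is $O(\ve)$. Hence
\[
[(1-\Phi)^{-1}]_{\rm fs}=(1-\Phi_{\rm ff})^{-1}\,\Phi_{\rm fs}\,[(1-\Phi)^{-1}]_{\rm ss}=O(\ve^{-1}).
\]
Positivity gives $\|G_{\rm sf}\|^2\le\|G_{\rm ss}\|$. So \eqref{two} is bounded as soon as $\|G_{\rm ss}\|=O(\ve^2)$.

By \eqref{G}, the kernel is a rational function of $x=i(\la-\la')$. Its $R$-matrix has four elementary factors, with arguments $x$, $x$ and $x\pm(1-\ve^2)$. By \eqref{spec}, the only singularities in $|x|\le1/2$ are simple poles at $x=\pm\ve^2$. Thus
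\[
G_{\rm ss}(x)=\frac{r_+}{x-\ve^2}+\frac{r_-}{x+\ve^2}+\text{regular part}.
\]
Give the two modules independent parameters $\ve,\ve'$, and let $|x|=1/2$. By (D), the expression \eqref{G} is analytic in $(\ve,\ve')$. For slow $A$ it vanishes at $\ve=0$: this is clear for off-diagonal $A$, and for $A=\varpi$ it holds because $\varpi$ commutes with $R$. For slow $C$ it vanishes at $\ve'=0$ for the same reason. Therefore $G_{\rm ss}(x)=O(\ve^2)$ on the circle.

By Cauchy's formula, $r_++r_-$ is $O(\ve^2)$, and so is the regular part on $|x|\le1/4$. Since $G(0)=1$, we also have $r_+-r_-=O(\ve^2)$. Finally, convolution with $(i\la\mp\ve^2)^{-1}$ has norm $2\pi$ in $L^2(\mathbb{R})$. This gives $\|G_{\rm ss}\|=O(\ve^2)$ and proves \eqref{carl}.
\end{proof}

\subsection{Invariance of the conserved charges}

A vector of $\cQ$ is only assumed to commute with $H$. The next proposition shows that it is then invariant under the whole hierarchy.

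\begin{prop}\label{inv}
For $Q\in\cQ$ and every unitary $N$, one has $\gamma_NQ=Q$.
\end{prop}

\begin{proof}
We first treat $\gamma_\la=\gamma_{V(i\la)}$, by means of a half-line boost. Let $W=V(i\la)^{\otimes m}$, and identify $\End W$ with the operators on the sites $1-m,\dots,0$. For a local $C\in\cK$, let $b_\la C$ be the class of $\theta^-_W(C)$. It does not depend on $m$, and $b_\la SC=\gamma_\la b_\la C$.

For $q\in\cH$ we can write $\theta^-_W(q)=\theta^-_{V(i\la)}Z$, where $Z\in\End_0V\otimes\cK$ and $\|Z\|=\|q\|$. Hence $\|b_\la q\|\le\|\Xi_{V(i\la)}\|\,\|q\|$. So the operators $b_\la$ are uniformly bounded on $\cH$ near $\la=0$, and they tend strongly to $1$.

The $R$-matrix of $V(i\la+i\mu)$ and $W$ is the monodromy matrix $T=T_{[1-m,0]}(i\mu)$. Thus \eqref{RLL} gives
\[
\Gamma_{V(i\la+i\mu)}\,\theta^-_W(q)=\theta^-_{V(i\la+i\mu)\otimes W}\big(T^{-1}qT\big).
\]
For large $m$ we have $T^{-1}qT=S(q+i\mu[H,q])+O(\mu^2)$, as in \eqref{reg}. Differentiating at $\mu=0$ and taking classes, we get, for local $q\in\cH$,
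\begin{equation}\label{boost}
\partial_\mu\big(\gamma_{\la+\mu}b_\la q\big)\big|_{\mu=0}=i\big(b_\la\delta_++\gamma_\la b_\la\delta_0+\gamma_\la^2b_\la\delta_-\big)q .
\end{equation}

Let $Q'=\PP B$ with $B$ local. The function $Q'(\la)=\gamma_\la^*Q'=\PP\gamma_\la^*B$ is real-analytic, with values in $\cQ$. Since $\delta_\pm$ are bounded, \eqref{boost} implies
\[
\big|\langle\partial_\la Q'(\la),b_\la q\rangle-i\langle Q'(\la),b_\la\delta q\rangle\big|\le C\,\|Q'(\la)-Q'\|\,\|q\|
\]
for small $\la$. The local vectors are a core for $\delta$, so this extends to $q\in\cQ$, where $\delta q=0$.

Suppose that $Q'(\la)=Q'+\la^rQ''+O(\la^{r+1})$, with $r\ge1$ and $Q''\ne0$. Take $q=Q''$, divide by $\la^{r-1}$ and let $\la\to0$. We find $r\|Q''\|^2=0$, a contradiction. So $Q'(\la)$ is constant. The vectors $Q'$ are dense in $\cQ$, and therefore $\gamma_\la=1$ on $\cQ$.

Now assume the claim for $M_{a,s}(i\la)$ and all real $\la$. It then holds for a product of two such modules and, by analytic continuation, for $N_\ve(\la)$. Proposition~\ref{deg} gives $Q=\vt\gamma_{N_\so}Q+(1-\vt)\gamma_{N_\st}Q$. Both operators are unitary, so both fix $Q$. Using $N_\so$ we obtain all $M_{a,1}$ by induction on $a$. Using $N_\st$ we then obtain all $M_{a,s}$ by induction on $s$. The general case follows by multiplicativity and analytic continuation.
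\end{proof}

\subsection{The linear equations}

Let $\sk(\la)=1/(2\cosh\pi\la)$. For a family of functions $f_{a,s}(\la)$, with $f_{0,s}=f_{n,s}=f_{a,0}=0$, put
\begin{equation}\label{K}
(\sK f)_{a,s}=\sk*\big(\vt_{a,s}(f_{a+1,s}+f_{a-1,s})+(1-\vt_{a,s})(f_{a,s+1}+f_{a,s-1})\big).
\end{equation}

\begin{prop}\label{lin}
Let $Q\in\cQ$ and $\alpha_{a,s}(\la)=\langle Q,\Delta_{a,s}(\la)Q\rangle$. Then
\begin{equation}\label{eq}
\alpha_{a,s}=(\sK\alpha)_{a,s}+\vt_{a,s}(1-\vt_{a,s})\;\sk*\big|c_{a,s}[Q]\big|^2 .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{add} and proposition~\ref{inv}, the quantity $\langle Q,\Delta_NQ\rangle$ is additive under tensor products. By \eqref{hol}, additivity extends to all admissible parameters. For $N=M_{a,s}(i\la-u)\otimes M_{a,s}(i\la+u)$ this gives
\[
U(\la,u):=\langle Q,\Delta_NQ\rangle=\alpha_{a,s}(\la+iu)+\alpha_{a,s}(\la-iu).
\]
So $U$ is harmonic in the strip $|u|<1/2$, even in $u$, and nonnegative.

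By \eqref{lim}, as $u\to1/2$ it converges in $L^1_{\rm loc}$ to the bracket in \eqref{K} for $f=\alpha$, plus $\vt(1-\vt)|c_{a,s}[Q]|^2$. A nonnegative harmonic function in the strip is the Poisson integral of its boundary measures, plus a term $(C_+e^{\pi\la}+C_-e^{-\pi\la})\cos\pi u$ with $C_\pm\ge0$ \cite{Wid}. At $u=0$ the Poisson kernel is $\sk$. We obtain \eqref{eq} up to the exponential terms. They are absent, because the equation for $(a,s+1)$ shows that $\sk*\alpha_{a,s}$ is finite.
\end{proof}

\section{Proofs of the main results}\label{s6}

\subsection{Resolution of the identity}

We iterate \eqref{eq}. All terms are nonnegative, so $\sK^j\alpha$ decreases to a solution of $f=\sK f$. By lemma~\ref{harm}, this solution equals $C(Q)\,a(n-a)s(s+n)$, where $C(Q)$ is a nonnegative Hermitian form on $\cQ$. Since $\alpha_{1,s}\ge f_{1,s}$, proposition~\ref{large} shows that $C(Q)=0$ when $Q\perp\fg$.

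If $Q\in\fg$, the $\fg$-invariance of $L_N$ shows that $\Xi_N^*Q=Q_N\otimes1$, where $Q_N$ is the action of $Q$ in $N$. Hence $c[Q]=0$, and $f_{1,1}=\alpha_{1,1}(0)=\|Q\|^2$.

The remaining series is summed in lemma~\ref{green}. For all $Q\in\cQ$ and real $\mu$ we obtain
\begin{equation}\label{planch}
\langle Q,\Delta_{1,1}(\mu)Q\rangle=\|Q^\fg\|^2+\sum_{a,s}\vt_{a,s}(1-\vt_{a,s})\int\rho_{a,s}(\la-\mu)\,\big|c_{a,s}[Q](\la)\big|^2d\la .
\end{equation}
Since $\Delta_{1,1}(0)=1$, the map $Q\mapsto(Q^\fg,c[Q])$ is an isometry into $\fg\oplus\bigoplus L^2(w_{a,s})$.

\subsection{Proof of theorems \ref{T1} and \ref{T2}}

By lemma~\ref{charges} and (D),
\begin{equation}\label{cX}
c_{a,s}[X_{b,r}(\mu)](\la)=\tau\big(R^{-1}\partial_uR\big|_{N_\st}\big)-\tau\big(R^{-1}\partial_uR\big|_{N_\so}\big).
\end{equation}
Here $R$ is the $R$-matrix of $M_{b,r}(u)$, at $u=i\mu$, with the middle term of \eqref{Tsys} centered at $i\la$.

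Take first $X_{1,1}(0)=h$. By (R1), the right-hand side becomes the sum of $\tau(L(i\la)^{-1})$ over the two factors of $N_\so$, minus the same sum for $N_\st$. For the module $M_{a,s}$,
\[
\tau\big(L(i\la)^{-1}\big)=\frac{as/n+(a-s)/2+i\la}{\la^2+\frac14(a+s)^2}.
\]
Substitution gives $c_{a,s}[h]=-2\pi\rho_{a,s}$.

Lemma~\ref{charges} and proposition~\ref{inv} show that $\chi_{a,s}(\la)=\langle X_{a,s}(\la),Q\rangle$ equals $\langle h,\Delta_{a,s}(\la)Q\rangle$. The polarization of \eqref{eq} therefore reads
\begin{equation}\label{chi}
\chi_{a,s}-(\sK\chi)_{a,s}=-2\pi\;\sk*\big(w_{a,s}\,c_{a,s}[Q]\big).
\end{equation}
Convolution with $\sk$ is injective on $L^2(\mathbb{R})$. So, if $Q$ is orthogonal to all $X_{a,s}(\la)$, then $c[Q]=0$, and $Q\in\fg$ by \eqref{planch}. This proves theorem~\ref{T1}.

Let $Q=\PP A$ with $A$ local. Then $\chi_{a,s}$ is rational, vanishes at infinity, and has no poles in $|{\rm Im}\,\la|<1$. By Cauchy's formula, it is the convolution of $\sk$ with $\chi_{a,s}(\la+\frac i2)+\chi_{a,s}(\la-\frac i2)$. Comparing \eqref{chi} with \eqref{dr}, we get $c[\PP A]=A^\dr$.

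It remains to show that the isometry is onto. Fix $a,s,\la$ and call the right-hand side of \eqref{cX} $g_{b,r}(\mu)$. It is a combination of logarithmic derivatives of determinants, and it does not depend on the normalization of $R$. As a function of the module $M_{b,r}(u)$ it is additive under tensor products. After multiplication by the dimension, it is also additive in exact sequences. Hence \eqref{Tsys} gives the identity of rational functions
\[
g_{b,r}(\mu+\tfrac i2)+g_{b,r}(\mu-\tfrac i2)=\vt_{b,r}(g_{b+1,r}+g_{b-1,r})+(1-\vt_{b,r})(g_{b,r+1}+g_{b,r-1}).
\]
The function $g_{b,r}$ vanishes at infinity and its poles are simple. By (R2), it has no poles in $|{\rm Im}\,\mu|\le1/2$, except possibly at $\mu=\la\pm i/2$ when $(b,r)=(a,s)$. By Cauchy's formula, the vectors $Y_{b,r}(\mu)=X_{b,r}(\mu)-(\sK X)_{b,r}(\mu)$ of $\cQ$ satisfy
\[
c_{a,s}[Y_{b,r}(\mu)](\la)=C_{a,s}\,\delta_{ab}\,\delta_{sr}\,\sk(\la-\mu).
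\]
They are $\fg$-invariant, hence orthogonal to $\fg$. They are nonzero, by \eqref{chi} with $Q=h$. So $C_{a,s}\ne0$. The translates of $\sk$ span a dense subspace of $L^2(w_{a,s})$, and theorem~\ref{T2} follows.\qed

\subsection{Proof of theorem \ref{T3} and corollary \ref{C}}

Differentiate \eqref{planch} at $\mu=0$ and use \eqref{D11}. We find that $\mathsf{v}=-\PP\delta'\PP$ is zero on $\fg$, and acts in $L^2(w_{a,s})$ as multiplication by $v_{a,s}$.

The sum over $x$ in \eqref{euler} equals $\langle e^{it\delta(k/t)}\hat A(k/t),\hat B(k/t)\rangle$. Up to $O(1/t)$, this is $\langle e^{iD}A,B\rangle$ with $D=t\delta+k\delta'$. Let $\zeta$ be in the domain of $\delta$. Since $\delta=D/t+O(1/t)$, we have
\begin{equation}\label{osc}
\int_{y_1}^{y_2}e^{iyD}\delta\zeta\,dy=O(1/t),\qquad e^{iD}\delta\zeta=-i\partial_t\big(e^{iD}\zeta\big)+O(1/t),
\end{equation}
for $0\le y_1\le y_2\le1$. The vectors $\delta\zeta$ are dense in $\cQ^\perp$. So the second relation shows that the time average of $e^{iD}$ tends to zero on $\cQ^\perp$.

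For $Q\in\cQ$, Duhamel's formula gives
\[
e^{iD}Q-e^{-ik\mathsf{v}}Q=ik\int_0^1e^{i(1-y)D}\,(1-\PP)\,\delta'e^{-iyk\mathsf{v}}Q\,dy .
\]
We approximate $(1-\PP)\delta'e^{-iyk\mathsf{v}}Q$ by step functions with values of the form $\delta\zeta$. The first relation in \eqref{osc} then shows that the integral tends to zero. The same argument applies to $e^{-iD}Q$. The limit in \eqref{euler} is therefore $\langle\PP A,e^{ik\mathsf{v}}\PP B\rangle$, and no average is needed if $A$ or $B$ is conserved. With theorem~\ref{T2}, this proves theorem~\ref{T3}.

The continuity equation reads $i\delta(k)\hat q(k)=(1-e^{ik})\hat\jmath(k)$. Its derivative at $k=0$ gives $\PP j=\mathsf{v}q$. By the mean ergodic theorem, the Drude weight is $\|\PP j\|^2=\|\mathsf{v}q\|^2$. This is corollary~\ref{C}.\qed

\section{Conclusion and discussion}

We have determined all extensive conserved quantities of the $\gln$-invariant chain at infinite temperature, together with the Euler-scale two-point functions of local operators. The string data \eqref{data} arise from representation theory, without any information on Bethe roots. The filling is a ratio of dimensions in \eqref{Tsys}, and the density is the Green function of \eqref{eq}.

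Our results do not cover finite temperature or nonzero chemical potentials, since the cyclicity of the state $\tau$ is used throughout. Nor do they cover the orthogonal and symplectic chains of \cite{LPR}. For those one would need unitary structures on all Kirillov--Reshetikhin modules and an analogue of appendix~\ref{A}. Finally, corollary~\ref{C} shows that the transport of the $\fg$-charges is slower than ballistic, but it gives no rate.

\appendix

\section{Large symmetric powers}\label{A}

In this appendix $M=M_{1,s}$, and all constants are independent of $s$. Let $J_s=[Ks,(K+1)s]$, where $K$ is a large fixed number.

\begin{prop}\label{large}
If $q\in\cH$ is orthogonal to $\fg$, then $s^{-3}\int_{J_s}\langle q,\Delta_{1,s}(\la)q\rangle\,d\la\to0$ as $s\to\infty$.
\end{prop}

\begin{proof}
{\it Step 1: local vectors.}
Let $q$ be a product of one-site operators on at least two consecutive sites, traceless at both ends. Such vectors span a dense subspace of $\fg^\perp$. As in proposition~\ref{deg}, $\Xi^*q$ consists of a fixed number of bounded terms and of the tail $(1-\cE^*)^{-1}y$. From \eqref{unit},
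\[
(1-\cE^*)A=\frac{\sum_{i,j}[E_{ij},[E_{ji},A]]}{2n\big(\la^2+\frac14(s+1)^2\big)},
\]
so that $\|(1-\cE^*)^{-1}\|\le Cs^2$ on $\End_0M$.

Let $f$ be a polynomial in the $E_{ij}/s$, with bounded degree and coefficients, and let $\sigma\in\End V$. Then $\tau_V(L^{-1}(f\otimes\sigma)L)=\tau(\sigma)f+s^{-1}f'$, where $f'$ is a polynomial of the same kind. Each of the two ends of $q$ therefore contributes a factor $s^{-1}$ to $y$. So $\|\Xi^*q\|=O(1)$, and it remains to prove
\begin{equation}\label{unif}
\Big\|\frac1s\int_{J_s}\Delta_{1,s}(\la)\,d\la\Big\|\le Cs^2 .
\end{equation}

\noindent{\it Step 2: reduction to a Markov chain.}
Regard $G$ as an integral operator for the measure $d\la/s$ on $J_s$, so that $0\le G\le1$. By \eqref{TT}, the norm in \eqref{unif} is at most
\begin{equation}\label{sum}
1+2\sum_{j\ge0}\|G\Phi^j\|\le1+2\sum_{j\ge0}\|G_j\|^{1/2},\qquad G_j=\Phi^{*j}G\,\Phi^j .
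\end{equation}
Let $x=i(\la-\la')$ be generic. By the crossing relation in (R3), there is an invariant operator $Y\propto R(x)^{-1}R(x+n)$ such that $\tau\big(Y\cL(A\otimes C)\big)=\tau(A)\tau(C)$. It is normalized by $\tau(Y)=1$.

The kernel of $G-G_j$ is the scalar product of $\tau_M(T_{[1,j]}AT_{[1,j]}^{-1})$ with the analogous vector for $C$ and $\la'$. So \eqref{int} and \eqref{G} give
\[
\big(A,G_j(\la,\la')C\big)=-\tau\big((Y-1)\,\cE^j(A^*R^{-1}CR)\big),\qquad\cE=\cE_{M(i\la)\otimes M(i\la')}.
\]
The $\fg$-module $\End M$ is multiplicity-free, so this kernel is a scalar on each component. To compute the scalar, put $C=A$ and average over an orthonormal basis of the component. The average of $A^*A$ is $1$, by Schur's lemma. By the Cauchy--Schwarz inequality, the average of $A^*R^{-1}AR$ then has operator norm at most $1$. Hence
\begin{equation}\label{Gj}
\|G_j(\la,\la')\|\le\min\big(1,\ \|\cE^{*j}(Y-1)\|_2\big).
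\end{equation}

\noindent{\it Step 3: the size of $Y$.}
Let $\Pi_m$, $0\le m\le s$, be the projection on the component of $M\otimes M$ with highest weight $(s+m,s-m)$, and let $p_m=\tau(\Pi_m)$. The operator $\mathcal{C}=\sum E_{ij}\otimes E_{ji}$ acts there by $c_m=m(m+1)-s$. Using Weyl's formula and taking differences, one checks that
\begin{equation}\label{F}
\sum_{l\ge m}p_l=F_m:=\prod_{l=1}^{n-1}\Big(1-\frac{m^2}{(s+l)^2}\Big),\qquad
\sum_{l\ge m}p_l\Big(c_l-\frac{s^2}n\Big)=\frac{n-1}n\,m^2F_m .
\end{equation}
By \eqref{spec}, the eigenvalues of $Y$ are proportional to $y_m=\prod_{l=1}^n\big((m+x+l)(m+1-x-l)\big)^{-1}$. With $D_m=\prod_{l=1}^{n-1}(m^2-(x+l)^2)$ one has
\[
(s-x)(s+x+n)\,p_my_m=\frac{F_m}{D_m}-\frac{F_{m+1}}{D_{m+1}} .
\]
Since $\tau(Y)=1$, the eigenvalues are $(s-x)(s+x+n)D_0\,y_m$. As $x$ is imaginary and $|x|\le s$, it follows that
\begin{equation}\label{Y}
\|Y\|\le C\,(s/|x|)^{2n}.
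\end{equation}

\noindent{\it Step 4: the spectral gap.}
Let $\Omega_1,\Omega_2$ be the operators $\Omega$ of the two factors, and let $L$ be the $L$-operator of their product. Both $\Omega_1+\Omega_2$ and the anticommutator of $\Omega_1$ and $\Omega_2$ commute with $\Pi_m$, while $[\Omega_1,\Omega_2]=[\mathcal{C},\Omega_1]$. Therefore, for $m\ne m'$,
\[
\Pi_mL\,\Pi_{m'}=\big(\tfrac12(c_m-c_{m'})+x\big)\,\Pi_m\Omega_1\Pi_{m'} .
\]
This vanishes unless $|m-m'|=1$. So $\cE^*$ acts on the span of the $\Pi_m$ as a reversible birth-and-death chain, with weights $p_m$ and conductances
\[
\kappa_m=\frac{m^2+|x|^2}{\|L\|^2}\;\|\Pi_m\Omega_1\Pi_{m-1}\|_2^2 .
\]
Take the trace of the identity $\tau_V[\Omega_1,[\Omega_1,\mathcal{C}]]=2(\mathcal{C}-s^2/n)$ against $\sum_{l\ge m}\Pi_l$ and use \eqref{F}. This gives $\|\Pi_m\Omega_1\Pi_{m-1}\|_2^2=(n-1)mF_m/2n$. Thus $\kappa_m\ge c\,m^3F_m/s^4$.

By the discrete Hardy inequality \cite{Mic}, for any $m_0$ the inverse spectral gap is at most a universal constant times the larger of
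\[
\sup_{m>m_0}F_m\sum_{m_0<l\le m}\kappa_l^{-1}\qquad\text{and}\qquad\sup_{m<m_0}\,(1-F_{m+1})\sum_{m<l\le m_0}\kappa_l^{-1}.
\]
For $m_0=\lfloor s/2\rfloor$ both are $O(s^2)$, because $F_m$ decreases and $1-F_m\le nm^2/s^2$. For large $K$, the operator $L/\|L\|$ is close to a scalar, so the chain has no negative eigenvalues. With \eqref{Gj} and \eqref{Y} we obtain
\[
\|G_j(\la,\la')\|\le\min\Big(1,\ C\Big(\frac s{|\la-\la'|}\Big)^{2n}e^{-cj/s^2}\Big).
\]
Schur's test gives $\|G_j\|\le Ce^{-c'j/s^2}$. Inserting this in \eqref{sum} proves \eqref{unif}.
\end{proof}

\section{Solution of the linear equations}\label{B}

We use the identities $(s+a)(s+n-a)=s(s+n)+a(n-a)$ and $\vt_{a,s}^{-1}-1=s(s+n)/a(n-a)$.

\begin{lemma}\label{harm}
Every finite nonnegative solution of $f=\sK f$ is a constant multiple of $a(n-a)s(s+n)$.
\end{lemma}

\begin{proof}
We follow the argument of Choquet and Deny \cite{CD}. The kernel satisfies $\sk(\la+y)\le e^{\pi|y|}\sk(\la)$, so each $f_{a,s}$ obeys the same inequality. Together with the equation, this shows that neighbouring components are comparable and that $\sk*\sk*f_{a,s}\le C_{a,s}f_{a,s}$. The ratio $(\sk*\sk)/\sk$ tends to infinity, so the integrals in \eqref{K} converge uniformly over the solutions with $f_{1,1}(0)=1$. These solutions therefore form a compact convex set.

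An extreme point dominates a multiple of each of its translates, so it is proportional to them. Hence it has the form $e^{b\la}f_{a,s}$ with $|b|<\pi$, and
\[
2\cos(b/2)\,f_{a,s}=\vt_{a,s}(f_{a+1,s}+f_{a-1,s})+(1-\vt_{a,s})(f_{a,s+1}+f_{a,s-1}).
\]
If $b\ne0$, then $f_{a,s+1}+f_{a,s-1}\le(2-c)f_{a,s}$ for large $s$, with $c>0$. No positive sequence has this property. So $b=0$, and in terms of second differences
\[
s(s+n)\,\nabla_s^2f=-a(n-a)\,\nabla_a^2f .
\]
The operator on the right is triangular on the polynomials divisible by $a(n-a)$. Its eigenvalues are $l(l+1)$, $1\le l\le n-1$. In the same way, the solutions of $s(s+n)\nabla_s^2\phi=l(l+1)\phi$ with $\phi_0=0$ are the multiples of a polynomial of degree $l+1$. Summation by parts shows that $\sum_af_{a,s}$ solves this equation with $l=1$. By positivity, $f_{a,s}=O(s^2)$. Thus only the mode $l=1$ occurs, and there is a single extreme point.
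\end{proof}

\begin{lemma}\label{green}
For nonnegative functions $\sigma_{a,s}$,
\[
\sum_{j\ge0}\big(\sK^j(\sk*\sigma)\big)_{1,1}(\mu)=\sum_{a,s}\int\rho_{a,s}(\la-\mu)\,\sigma_{a,s}(\la)\,d\la .
\]
\end{lemma}

\begin{proof}
The kernel of the left-hand side is the minimal nonnegative solution of the adjoint system
\begin{equation}\label{adj}
\rho_{a,s}=\delta_{a1}\delta_{s1}\,\sk+\sk*\sum_\pm\big(\vt_{a\pm1,s}\,\rho_{a\pm1,s}+(1-\vt_{a,s\pm1})\,\rho_{a,s\pm1}\big),
\end{equation}
where terms with indices out of range are omitted.

Let $\omega$ be the Fourier variable, $z=e^{-|\omega|/2}$ and $m=a+s$. The transform of $\sk$ is $(z+z^{-1})^{-1}$. The transform of the function $\rho_{a,s}$ in \eqref{data} is $(s+n-a)\,g_m/n$, where
\[
g_m=\frac{z^{m-1}}{m-1}-\frac{z^{m+1}}{m+1}.
\]
Then \eqref{adj} reduces to
\[
(z+z^{-1})\,g_m=\delta_{m,2}+\frac{m+2}{m+1}\,g_{m+1}+\frac{m-2}{m-1}\,g_{m-1},
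\]
with the last term omitted for $m=2$. This identity holds, so \eqref{data} is a solution.

Let $d_{a,s}\ge0$ be its difference with the minimal solution. Then $s(s+n)\vt_{a,s}\,d_{a,s}$ solves $f=\sK f$. By lemma~\ref{harm} it is constant in $\la$. It is also integrable, so it is zero.
\end{proof}

\end{document}
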